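\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Prob}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}

\title{Absolute Continuity of Furstenberg Measures Via Flattening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Furstenberg measure of a finitely supported, Zariski dense random walk with algebraic entries on a simple Lie group is absolutely continuous unless it realizes the Poisson boundary. In particular, it is absolutely continuous once the entropy of the walk exceeds the sum of its positive Lyapunov exponents in the adjoint representation. For walks generating a non-discrete group, this condition is also necessary. The main step is a flattening theorem: any entropy that the flag variety fails to record makes the walk locally almost full-dimensional in the group. We also obtain a formula for the Furstenberg entropy, and for the entropy dimension of harmonic measures on the boundary of real hyperbolic space of any dimension.
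\end{abstract}

\maketitle

\section{Introduction}

\subsection{The entropy threshold for absolute continuity}

Let $G$ be a connected non-compact simple real Lie group with trivial center, of dimension $D$, acting on its Lie algebra $\g$. Let $\mu$ be a finitely supported probability measure on $G$. We always assume that $\supp\mu$ generates a Zariski dense semigroup. The flag variety $\B=G/P$ then carries a unique $\mu$-stationary probability measure $\nu$, the \emph{Furstenberg measure}.

Let $h=\lim H(\mu^{*n})/n$ be the entropy of the walk and $\lambda$ its Lyapunov vector. Write $2\rho(\lambda)$ for the sum of the positive eigenvalues of $\ad\lambda$, with multiplicity. For $G=\mathrm{PSL}_2(\R)$ this is twice the Lyapunov exponent. For the isometry group of a real, complex, quaternionic or Cayley hyperbolic space, it is the volume entropy times the drift. We call $\mu$ \emph{algebraic} if its support has algebraic entries in some basis of $\g$.

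\begin{thm}\label{thm:main}
If $\mu$ is algebraic and $h>2\rho(\lambda)$, then $\nu$ is absolutely continuous. Conversely, if $\nu$ is absolutely continuous and the semigroup generated by $\supp\mu$ is a non-discrete group, then $h>2\rho(\lambda)$.
\end{thm}

We derive this from a dichotomy that does not mention $\lambda$. Fix a left-invariant Riemannian metric on $G$. Call $\mu$ \emph{Diophantine} if, for some $C$ and all $n$, distinct points of $\supp\mu^{*n}$ are at distance at least $e^{-Cn}$. Algebraic measures are Diophantine by Liouville's inequality. The Furstenberg entropy
\[
h_\nu=\sum_g\mu(g)\int\log\frac{dg\nu}{d\nu}\,d(g\nu)
\]
satisfies $h_\nu\le h$, with equality exactly when $(\B,\nu)$ is the Poisson boundary \cite{KV}.

\begin{thm}\label{thm:dichotomy}
Let $\mu$ be Diophantine. Either $(\B,\nu)$ is the Poisson boundary of $\mu$, or $\nu$ has a density $\varphi$ with $\int\varphi\log^A(2+\varphi)<\infty$ for every $A$. Moreover,
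\[
h_\nu=\min\{h,\,2\rho(\lambda)\}.
\]
\end{thm}

\begin{remark}
For discrete groups the first alternative always holds \cite{Led}. We do not prove that $\varphi\in L^p$ for some $p>1$, and we do not treat products of simple groups.
\end{remark}

\subsection{Flattening of random walks}

Khalil \cite[\S1.2]{Kh} showed that iterated convolutions of a measure on $\R^d$ that does not concentrate near hyperplanes have dimension tending to $d$. He applied this to Patterson--Sullivan measures to prove exponential mixing of geodesic flows. Such flattening theorems do not say how much entropy is needed, and they stop short of absolute continuity. Theorem~\ref{thm:dichotomy} rests on a flattening theorem with a sharp entropy hypothesis.

Fix nested partitions $\mathcal D_\tau$ of $G$, $0<\tau\le1$, whose cells have diameter $O(\tau)$ and contain a ball of radius $\gg\tau$. Given a large parameter $N$, let $[g]_k$ be the cell of $g$ at scale $\tau=e^{-kN}$. Thus $[g]_0$ has size about one.

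\begin{thm}\label{thm:flat}
Let $\mu$ be Diophantine with $h>h_\nu$. For every $\e>0$ there is $C$ such that the following holds for all $k>0$ and $t\ge Ck$. If $g$ has law $\mu^{*n}$ with $n=\lfloor tN\rfloor$, then with probability tending to $1$ as $N\to\infty$,
\[
\mu^{*n}([g]_k)\le e^{-(D-\e)kN}\,\mu^{*n}([g]_0).
\]
\end{thm}

\subsection{Hyperbolic spaces and walks near the identity}

\begin{cor}\label{cor:dim}
Let $\mu$ be a Diophantine walk on $\mathrm{Isom}^+(\mathbb H^{d+1}_\R)$, $d\geq1$, with drift $\chi$. Its harmonic measure on $S^d$ has entropy dimension $\min\{d,h/\chi\}$, and is absolutely continuous if $h>d\chi$.
\end{cor}

The next consequence puts no restriction on the heights of the entries.

\begin{cor}\label{cor:near}
For every $p_0>0$, a maximal compact subgroup of $G$ has a neighborhood with the following property. Every symmetric algebraic $\mu$ supported in it, with all atoms of mass at least $p_0$, has an absolutely continuous Furstenberg measure.
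\end{cor}

\subsection{Prior results}

Kaimanovich and Le Prince \cite{KL} constructed singular Furstenberg measures and conjectured that finite support always forces singularity. B\'ar\'any, Pollicott and Simon \cite{BPS} disproved this. They obtained absolute continuity above the entropy threshold for almost every parameter in certain families in $\mathrm{SL}_2(\R)$.

Explicit absolutely continuous examples are due to Bourgain \cite{Bo2}, Boutonnet--Ioana--Salehi Golsefidy \cite{BISG}, Benoist--Quint \cite{BQ2}, Lequen \cite{Leq} and Kogler \cite{Ko}. These are specially chosen walks, typically very close to the identity. For $\mathrm{PSL}_2(\R)$, Kittle \cite{Ki} proved absolute continuity when the ratio of entropy to Lyapunov exponent exceeds a large quantity depending on the heights of the entries. To our knowledge, the sharp threshold was not known for any $G$.

The dimension formula in Corollary~\ref{cor:dim} is due to Hochman and Solomyak \cite{HS} for $d=1$, and to Rapaport and Ren \cite{RR} for $d=2$. We use neither result. Absolute continuity of convolutions and projections of fractal measures is studied in \cite{ARW,JS}.

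Our induction on dimension follows the multislicing method of B\'enard and He \cite{BH1,BH2} for walks on finite volume quotients $G/\Lambda$. The decomposition into anisotropic boxes, the pairing of subcritical with supercritical projection estimates, and the use of submodularity for the former come from their work. We prove the versions we need. Our only input from additive combinatorics is Bourgain's projection theorem \cite{Bo1}, in the form due to He \cite{He}.

\subsection{Outline of the argument}

On $G$ itself the walk escapes to infinity, and a typical unit cell has mass about $e^{-h_\nu n}$ (Section~\ref{sec:prelim}). The new idea is to measure information relative to this baseline.

Write the walk as a long block followed by a short one. A small cell around the product reveals two things. First, it reveals the direction in which the short block ends, which is worth the Furstenberg entropy of the reversed walk. This pays exactly for the growth of the baseline. Second, given the short block, it confines the long block to a box in general position.

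Section~\ref{sec:proj} estimates projections along the sides of such boxes. Section~\ref{sec:flat} deduces that a positive local dimension, which $h>h_\nu$ supplies, must increase to $D$. Section~\ref{sec:ac} converts this into a contraction in total variation. Section~\ref{sec:proofs} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flags}

Fix a maximal compact subgroup $K$ and the associated inner product on $\g$. Let $\Leb$ be the $K$-invariant probability measure on $\B$. The vector $\lambda$ is regular \cite{BQ1}. Let $\theta_1>\dots>\theta_p$ be the eigenvalues of $\ad\lambda$, with eigenspaces $\g_i$ of dimension $d_i$. Then $\theta_p=-\theta_1$ and $\sum d_i\theta_i=0$. Put
\[
F_i(gP)=\Ad(g)(\g_1\oplus\dots\oplus\g_i),\qquad 1\le i<p.
\]
The space $\g_1$ is the highest root space. Bracketing with a non-zero vector of $\g_1$ embeds $\g_p$ in $\ker\ad\lambda$, so $d_1\le D/3$.

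We embed $\B$ in a Euclidean space by the orthogonal projections onto the $F_i(y)$. A property holds \emph{generically} on $\B^r$ if it holds outside the zero set of a non-zero polynomial.

\subsection{Products of random matrices}

Let $\gamma_i$, $i\in\mathbb Z$, be independent with law $\mu$. Put $g_n=\gamma_1\cdots\gamma_n$ and $\nu_n=\mu^{*n}*\Leb$. We use four standard facts. They also apply to the law $\check\mu$ of $\gamma_1^{-1}$, whose Furstenberg measure we denote by $\check\nu$.

\begin{enumerate}
\item[(A)] \emph{Contraction} \cite{BQ1}. There is $c_0>0$ with $\sup_{y,y'}\mathbb E\,d(g_ny,g_ny')\ll e^{-2c_0n}$. Hence $g_ny$ converges to a point $\xi$ of law $\nu$, and $d(g_ny,\xi)\le e^{-c_0n}$ with probability tending to $1$. Also $|\nu_n(\phi)-\nu(\phi)|\ll e^{-c_0n}\mathrm{Lip}(\phi)$.

\item[(B)] \emph{Tracking} \cite{Ka}. If $u\in K$ satisfies $uP=\xi$, then almost surely $g_n=u\exp(n\lambda)b_n$ with $\log\|b_n^{\pm1}\|=o(n)$.

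\item[(C)] \emph{Regularity.} For all $r,j$ there is $c>0$ such that every non-zero polynomial $\Phi$ of degree at most $j$ on $\B^r$ satisfies
$\nu^{\otimes r}(|\Phi|\le\tau\sup|\Phi|)\ll\tau^{c}$.

\item[(D)] \emph{Entropy} \cite{KV}. Almost surely, $-\frac1n\log\mu^{*n}(g_n)\to h$ and $\frac1n\log\frac{dg_n\nu}{d\nu}(\xi)\to h_\nu$.
\end{enumerate}

For $r=1$, (C) is Guivarc'h's regularity theorem \cite[Theorem 14.1]{BQ1}. Indeed, $\Phi$ is a linear form in a tensor power of the unit Pl\"ucker vectors of the $F_i(y)$, and these tensors span a proximal irreducible representation. The general case follows by treating one variable at a time. In particular, generic properties hold $\nu^{\otimes r}$-almost surely.

\subsection{Information and notational conventions}

Random variables will depend on $N\to\infty$. The symbols $o(1)$ and $o(N)$ denote errors that are small \emph{in probability}. We write $[y]_k$ and $(w)_k$ for the cells at scale $e^{-kN}$ of nested partitions of $\B$ and of $\g$. For a subspace $V$, we identify $w\bmod V$ with the orthogonal projection of $w$ to $V^\perp$.

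For $A$ discrete and $Z$ arbitrary, let $I(A\mid Z)$ be $-\log\Prob(A=a\mid Z)$ evaluated at $a=A$. This is a random variable, and it obeys the following rules.
\begin{enumerate}
\item[(I1)] $I(A,A'\mid Z)=I(A\mid Z)+I(A'\mid A,Z)$.
\item[(I2)] $I(A\mid Z,Z')\le I(A\mid Z)+o(N)$, because the exponential of the difference of the two informations has expectation at most $1$.
\item[(I3)] If, with probability tending to $1$, $A$ lies in a set of at most $e^{aN}$ values determined by $Z$, then $I(A\mid Z)\le aN+o(N)$.
\end{enumerate}
Write $A\prec Z$ if the hypothesis of (I3) holds for every $a>0$. By these rules, adjoining $A$ to a list of variables containing $Z$ then changes information by $o(N)$. So we may compute as if $A$ were a function of $Z$.

\subsection{The information in a unit cell}

\begin{lem}\label{lem:cell}
As $N\to\infty$, we have $I([g_N]_0)=h_\nu N+o(N)$.
\end{lem}

\begin{proof}
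Put $Z=[g_N]_0$. By (B), $Z\prec\xi$. Hence
\[
I(Z)=I(g_N)-I(g_N\mid Z)\le I(g_N)-I(g_N\mid Z,\xi)+o(N)=I(g_N)-I(g_N\mid\xi)+o(N).
\]
The last difference equals $\log\frac{dg_N\nu}{d\nu}(\xi)$, which is $h_\nu N+o(N)$ by (D).

Since $0\le I(Z)\ll N$ surely, it remains to show that $\mathbb E\,I(Z)\ge(h_\nu-o(1))N$. Write $\mathrm{MI}$ for Shannon mutual information, and let $\xi_i$ be the limit flag of $\gamma_i\gamma_{i+1}\cdots$. Then $\mathrm{MI}(\gamma_i;\xi_i)=h_\nu$. Given $\e>0$, choose a finite partition $\mathcal P$ of $\B$ with $\nu$-null boundaries such that $\mathrm{MI}(\gamma_i;\mathcal P(\xi_i))\ge h_\nu-\e$.

Given $\gamma_1,\dots,\gamma_{i-1}$, the cell $Z$ determines $\gamma_i\cdots\gamma_N$ up to a bounded factor on the right. By (B), this predicts $\mathcal P(\xi_i)$ with error probability tending to $0$ as $N-i\to\infty$. Fano's inequality gives
\[
\mathrm{MI}(\gamma_i;Z\mid\gamma_1,\dots,\gamma_{i-1})\ge h_\nu-2\e
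\]
when $N-i$ is large. These terms sum to $\mathbb E\,I(Z)$.
\end{proof}

\section{Projections Along a Random Flag}\label{sec:proj}

This section shows that projection along $F_i(y)$ retains at least a proportional share of information, and strictly more in intermediate dimensions.

Fix $s>0$. Let $w=w_N$ be a random vector in a fixed bounded subset of $\g$, and let $Z=Z_N$ be any random variable. Let $y$ have law $\nu$ and be independent of $(w,Z)$. For $0\le j\le s$, and for a random subspace $V$ independent of $(w,Z)$, put
\[
A(j)=\frac1N I((w)_j\mid Z),\qquad
\sigma(V)=\frac1N I\big((w\bmod V)_s\mid Z,V\big)-\frac{\codim V}{D}A(s).
\]

\begin{prop}\label{prop:proj}
\begin{enumerate}
\item For every $i$, we have $\sigma(F_i(y))\ge-o(1)$.
\item For every $\kappa>0$ there is $\e>0$, depending only on $\kappa$ and $\mu$, such that the probability of the following event tends to $0$:
\[
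A(j)\ge\kappa j-\e s\ \text{ for all }j\le s,\qquad A(s)\le(D-\kappa)s,\qquad \sigma(F_1(y))\le\e s.
\]
\end{enumerate}
\end{prop}

\subsection{Words and submodularity}

Fix $F=F_i$. Let $y_1,y_2,\dots$ have law $\nu$ and be independent of each other and of $(w,Z)$. A \emph{word} is an expression formed from $F(y_1),F(y_2),\dots$ by finitely many sums and intersections. A word has a generic dimension, and defines a $G$-equivariant rational map to a Grassmannian. The span of its generic values is $G$-invariant. Since $\g$ is irreducible, we obtain:
\begin{equation}\label{eq:escape}
\text{a generically non-zero word is generically not contained in a given proper subspace.}
\end{equation}

For words $V$ and $W$, we claim that
\begin{equation}\label{eq:submod}
\sigma(V+W)+\sigma(V\cap W)\le\sigma(V)+\sigma(W)+o(1).
\end{equation}
Condition throughout on $Z$ and the $y_j$. Let $a,b,c,d$ be the cells at scale $e^{-sN}$ of $w$ modulo $V$, $W$, $V+W$, $V\cap W$ respectively. The angles between $V$ and $W$ do not depend on $N$. Hence $d\prec(a,b)$, $c\prec a$ and $c\prec b$. So, up to $o(N)$,
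\[
I(d)\le I(a)+I(b\mid a)\le I(a)+I(b\mid c)=I(a)+I(b)-I(c).
\]
The codimensions satisfy the corresponding equality, and \eqref{eq:submod} follows.

\subsection{Proof of Proposition~\ref{prop:proj}(1)}

We show that $\sigma(V)\ge-o(1)$ for every word $V$. By (I3), $|\sigma(V)|\le Ds+o(1)$. We may therefore pass to a subsequence along which the countable family $(\sigma(V))_V$ converges in law. Denote the limit by $(\bar\sigma(V))_V$. It is bounded and satisfies \eqref{eq:submod} without error. It vanishes on words that are generically $0$ or $\g$, and its law is invariant under relabeling the variables.

Let $L_j$ be the infimum of $\bar\sigma$ over words in $y_j,y_{j+1},\dots$, and let $L=\lim_jL_j$. Suppose that $L<0$ at some sample point. Given $0<\eta<|L|$, choose $j$ with $L_j\ge L-\eta$. Choose words $V_1,\dots,V_D$ in pairwise disjoint sets of variables, all of index at least $j$, with $\bar\sigma(V_i)\le L+\eta<0$.

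These words are generically non-zero, so their sum is generically $\g$ by \eqref{eq:escape}. For each partial sum $S$,
\[
\bar\sigma(S+V_i)\le\bar\sigma(S)+\bar\sigma(V_i)-\bar\sigma(S\cap V_i)\le\bar\sigma(S)+2\eta.
\]
Therefore $0\le L+2D\eta$, which is false for small $\eta$. Thus $L\ge0$ almost surely. Shifting the variables of $V$ to infinity does not change the law of $\bar\sigma(V)$, so $\bar\sigma(V)\ge0$ almost surely. \qed

\medskip
Together with \eqref{eq:submod}, this has the following consequence. If a word $V$ in $y_1,\dots,y_r$ has $|V|$ letters, then
\begin{equation}\label{eq:subadd}
\sigma(V)\le|V|\max_{j\le r}\sigma(F(y_j))+o(1).
\end{equation}

\subsection{A word in general position}

From now on $F=F_1$. The projection theorem needs subspaces that avoid every subspace of complementary dimension. The family $F_1(y)$ may fail to do so, but some word does.

\begin{lem}\label{lem:word}
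There is a word $V$, of generic codimension $q$ with $0<q<D$, such that for each $q$-dimensional subspace $S$ we generically have $V\cap S=0$.
\end{lem}

When $d_1=1$, for instance when $G$ is split, one can take $V=F(y_1)+\dots+F(y_{D-1})$, by \eqref{eq:escape}.

\begin{proof}
Let $q\le D/3$ be the least positive generic dimension of a word. Let $U_1,U_2,\dots$ be copies of such a word in disjoint sets of variables. By minimality, $U_i$ generically either lies in a given word or meets it trivially. With \eqref{eq:escape}, this shows that $\ell=D/q\ge3$ is an integer, and that any $\ell$ of the $U_i$ generically have direct sum $\g$.

Freeze the variables of $U_1,\dots,U_{\ell+1}$ at a point that is generic for all of the countably many words. Identify $\g$ with $U^\ell$ so that $U_1,\dots,U_\ell$ are the coordinate subspaces and $U_{\ell+1}$ is the diagonal. Call an $\End(U)$-valued rational function of the remaining variables \emph{definable} if its graph in $U_1\oplus U_2$ is a word.

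Since $\ell\ge3$, the von Staudt constructions \cite[Part II]{vN} apply. They move graphs between any two pairs of coordinates, and they show that sums, differences and products of definable functions are definable. Moreover,
\[
U_{\ell+2}=\{(x,S_2x,\dots,S_\ell x):x\in U\}
\]
with each $S_i$ definable. Let $\mathcal A$ be the real algebra spanned by the values of definable functions. Let $\K=\End_G(\g)$, which is $\R$ or $\C$. All words are $\K$-subspaces, so $\mathcal A\subset\End_\K(U)$.

\textbf{Step 1: $\mathcal A=\End_\K(U)$.}
Let $\mathcal E\subset\End(\g)$ be the unital algebra generated by the projections associated with all decompositions of $\g$ into $\ell$ generic values of the word $U_1$. It is normalized by $G$. It lies in the matrix algebra $M_\ell(\mathcal A)$, because a generic decomposition is given by the columns of an invertible element of $M_\ell(\mathcal A)$.

The radical of $\mathcal E$ maps $\g$ onto a proper $G$-invariant subspace. So the radical is zero, and all derivations of $\mathcal E$ are inner. Thus $\ad=b+c$, where $b$ and $c$ are commuting representations of $\g$, $b$ takes values in $\mathcal E$, and $c$ centralizes $\mathcal E$.

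The adjoint representation of a simple Lie algebra is not a tensor product of two non-trivial representations. Hence $b=0$ or $c=0$. If $b=0$, then the ranges of the projections are $G$-invariant, which is absurd. So $\ad\g\subset\mathcal E$. Burnside's theorem gives $\mathcal E\supset\End_\K(\g)$, and Step 1 follows.

\textbf{Step 2: some definable function has Zariski dense image in $\mathcal A$.}
Choose a definable $T$ whose image has Zariski closure $Y$ of maximal dimension. This closure is irreducible. Let $T'$ be a copy of $T$ in new variables. Maximality, applied to $T+T'$, shows that $Y$ is a coset of a real subspace $\mathcal A_0$.

Applying maximality to $T+T''T'$ and $T+T'T''$, for any definable $T''$, shows that $\mathcal A_0$ is a two-sided ideal. It is non-zero because some $S_i$ is non-constant. Since $\mathcal A$ is simple, $Y=\mathcal A$.

\textbf{Step 3: conclusion.}
Take copies $T_2,\dots,T_\ell$ of $T$ in disjoint variables, and put
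\[
V=\{x\in U^\ell:x_1=T_2x_2+\dots+T_\ell x_\ell\}.
\]
This is a sum of graphs, hence a word. Its values are Zariski dense among the $\K$-subspaces of real codimension $q$.

It remains to note that some $\K$-linear map $\g\to U$ is injective on $S$. For $\K=\R$ this is clear. For $\K=\C$, write $S$ as the direct sum of $S\cap iS$ and a totally real subspace. A complex linear map can be prescribed to be any complex linear map on the first summand and any real linear map on the second. So it can be made injective on $S$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:proj}(2)}

Write $|E|_\delta$ for the $\delta$-covering number of $E$. For subspaces of complementary dimensions, let $|V\wedge S|$ be the absolute determinant of a union of orthonormal bases.

\begin{thm}[{\cite[Theorem 1]{He}}]\label{thm:He}
Given an integer $0<q<D$ and real numbers $0<a<D$ and $\kappa>0$, there is $\e_1>0$ such that the following holds for all small $\delta$. Let $E$ be a subset of the unit ball of $\R^D$, and let $V$ be a random subspace of codimension $q$. Suppose that $|E|_\delta\ge\delta^{-a+\e_1}$. Suppose also that, for all $\tau\ge\delta$, all $x$ and all $q$-dimensional $S$,
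\[
|E\cap B(x,\tau)|_\delta\le\delta^{-\e_1}\tau^\kappa|E|_\delta,\qquad
\Prob(|V\wedge S|\le\tau)\le\delta^{-\e_1}\tau^\kappa.
\]
Then, with probability at least $1-\delta^{\e_1}$, every $E'\subset E$ with $|E'|_\delta\ge\delta^{\e_1}|E|_\delta$ satisfies
\[
|E'\bmod V|_\delta\ge\delta^{-qa/D-\e_1}.
\]
\end{thm}

By compactness, $\e_1$ may be chosen uniformly for $a$ in a compact subset of $(0,D)$.

Let $V=V(y_1,\dots,y_r)$ be the word from Lemma~\ref{lem:word}. Pair a polynomial Pl\"ucker vector of $V$ with a unit Pl\"ucker vector of $S$. This gives a compact family of non-zero polynomials on $\B^r$. By (C), $\Prob(|V\wedge S|\le\tau)\ll\tau^c$, uniformly in $S$.

Decreasing $\kappa$, assume $\kappa\le c$. Let $\e_1$ be given by Theorem~\ref{thm:He} for $a\in[\kappa/2,D-\kappa]$. Choose
\[
\e<\frac{\min\{\kappa,\e_1\}}{8|V|},
\]
and put $\delta=e^{-sN}$. Let $\mathcal F$ be the event defined by the two conditions on $A$. It is determined by $Z$ and $(w)_s$. We claim that
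\begin{equation}\label{eq:gain}
\Prob\big(\mathcal F\cap\{\sigma(V)\le\e_1s/4\}\big)\to0.
\end{equation}

Condition on $Z$. Sort the $\delta$-cells in $\mathcal F$ into $O(1/\e)$ classes, so that all cells of a class have mass in $[\delta^{a+\e},\delta^a]$ for a single $a\in[\kappa/2,D-\kappa]$. Classes of total mass less than $\delta^\e$ are negligible. Any other class $E$ satisfies
\[
|E|_\delta\gg\delta^{-a+\e},\qquad
|E\cap B(x,\tau)|_\delta\ll\delta^{-a-2\e}\tau^\kappa\ll\delta^{-3\e}\tau^\kappa|E|_\delta.
\]
So Theorem~\ref{thm:He} applies to $E$, after a bounded rescaling.

Let $E'$ be the set of points of $E$ whose cell modulo $V$ has conditional probability at least $\delta^{qa/D+\e_1/2}$. Then $|E'\bmod V|_\delta\ll\delta^{-qa/D-\e_1/2}$. Outside a set of $V$ of probability $\delta^{\e_1}$, it follows that $|E'|_\delta<\delta^{\e_1}|E|_\delta$, so $E'$ has mass $O(\delta^{\e_1-\e})$. On $E\setminus E'$ we have $\sigma(V)\ge(\e_1/2-\e)s$. This proves \eqref{eq:gain}.

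Now suppose that the event in the proposition has probability at least $\beta>0$ along a subsequence. Given $(w,Z)$, the variables $\sigma(F(y_j))$ are independent and identically distributed. By Jensen's inequality, the event
\[
\mathcal F\cap\Big\{\max_{j\le r}\sigma(F(y_j))\le\e s\Big\}
\]
has probability at least $\beta^r$. On this event, \eqref{eq:subadd} gives $\sigma(V)\le\e_1s/8+o(1)$. This contradicts \eqref{eq:gain}. \qed

\section{Dimension Increase Along the Walk}\label{sec:flat}

We now prove Theorem~\ref{thm:flat}. Write $g(t)=g_{\lfloor tN\rfloor}$ and
\[
X(t,k)=\frac1N I\big([g(t)]_k\mid[g(t)]_0\big).
\]
This is non-decreasing in $k$. By (I3) and Lemma~\ref{lem:cell},
\begin{equation}\label{eq:baseline}
0\le X(t,k)\le Dk+o(1),\qquad \frac1N I([g(t)]_k)=h_\nu t+X(t,k)+o(1).
\end{equation}

\subsection{The effect of one block}

Given $k>0$, put
\[
m=\frac{k}{4\theta_1},\qquad k_i=k-m\theta_i,\qquad s=k_2-k_1.
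\]
Then $3k/4=k_1<\dots<k_p=5k/4$ and $\sum_i(d_i/D)k_i=k$.

\begin{lem}\label{lem:step}
If $t\ge k/c_0$, then
\[
X(t+m,k)\ge(h_{\check\nu}-h_\nu)m+\sum_{i=1}^p\frac{d_i}{D}X(t,k_i)+\sigma-o(1).
\]
Here $\sigma$ is the quantity $\sigma(F_1(y))$ of Proposition~\ref{prop:proj}, for data $(w,Z)$ satisfying
$A(j)=X(t,k_1+j)-X(t,k_1)+o(1)$ uniformly in $j\in[0,s]$.
\end{lem}

\begin{proof}
Write $g(t+m)=g(t)b$, and let $Q=[g(t+m)]_k$. Let $y$ be the limit flag of the walk started after time $t$. The pair $(b,y)$ is independent of $g(t)$, and $y$ has law $\nu$.

\textbf{Step 1: $Q$ records the end of the block.}
Put $n=\lfloor(t+m)N\rfloor$, and let $\check y$ be the limit flag of the reversed walk $\gamma_n^{-1}\gamma_{n-1}^{-1}\cdots$. Fix $y_0\in\B$. The cell $Q$ determines $g(t+m)^{-1}y_0$ to within $O(e^{-kN})$. By (A), this point is within $e^{-c_0tN}\le e^{-kN}$ of $\check y$, with probability tending to $1$. Hence $[\check y]_k\prec Q$.

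By (B), $b^{-1}=\check u\exp(mN\check\lambda)b'$. Here $\check u\in K$ represents $\check y$, $\check\lambda$ is the Lyapunov vector of $\check\mu$, and $\|b'^{\pm1}\|=e^{o(N)}$. Conjugation by $\exp(-mN\check\lambda)$ expands $\g$ by at most $e^{\theta_1mN}\le e^{kN}$. Therefore
\[
[b^{-1}]_0\prec[\check y]_k\prec Q.
\]
Lemma~\ref{lem:cell} for $\check\mu$, together with (I1) and (I2), gives
\begin{equation}\label{eq:memory}
I(Q)\ge h_{\check\nu}mN+I(Q\mid b,y)-o(N).
\end{equation}

\textbf{Step 2: given the block, $Q$ is a box.}
Given $b$, the cell $Q$ determines $g(t)$ up to a right factor in $bB(1,O(e^{-kN}))b^{-1}$. By (B), $b=u\exp(mN\lambda)b''$ with $uP=y$ and $\|b''^{\pm1}\|=e^{o(N)}$. So the logarithm of this factor lies in a box with side $e^{-k_iN+o(N)}$ in the direction $\Ad(u)\g_i$.

Write $g(t)=g_*\exp v$, where $g_*$ is a fixed base point of the cell $[g(t)]_{k_1}$. Since $k_p\le2k_1$, the group law in the coordinate $v$ is additive at all the scales $e^{-k_iN}$. Put
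\[
R_i=(v\bmod F_i(y))_{k_{i+1}},\qquad 1\le i<p.
\]
It follows that $([g(t)]_{k_1},R_1,\dots,R_{p-1})\prec(Q,b,y)$. Moreover, $R_j\prec([g(t)]_{k_i},y)$ for $j<i$. By independence, (I1) and (I2),
\begin{equation}\label{eq:box}
I(Q\mid b,y)\ge I([g(t)]_{k_1})+\sum_{i=1}^{p-1}I\big(R_i\mid[g(t)]_{k_i},y\big)-o(N).
\end{equation}

\textbf{Step 3: projections.}
For the $i$-th term, take $Z=[g(t)]_{k_i}$ and $w=e^{k_iN}(v-v_Z)$, where $v_Z$ is the coordinate of a base point of $Z$. Given $Z$, the cells $(w)_j$ and $[g(t)]_{k_i+j}$ determine each other up to boundedly many choices, for $j\le k_{i+1}-k_i$. So
\[
A(j)=X(t,k_i+j)-X(t,k_i)+o(1).
\]
By monotonicity and (I3), this holds uniformly in $j$.

Proposition~\ref{prop:proj}(1) shows that the $i$-th term of the sum in \eqref{eq:box}, divided by $N$, is at least
\[
\frac{d_{i+1}+\dots+d_p}{D}\big(X(t,k_{i+1})-X(t,k_i)\big)-o(1).
\]
For $i=1$ the excess over this main term is $\sigma+o(1)$, by definition. Summing by parts and using \eqref{eq:baseline} and \eqref{eq:memory} proves the lemma.
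\end{proof}

\subsection{Symmetry of the Furstenberg entropy}

Let $\mathsf P(\alpha)$ be the following statement: there is $C$ such that $X(t,k)\ge\alpha k-o(1)$ whenever $k>0$ and $t\ge Ck$. It is true for $\alpha=0$ and false for $\alpha>D$.

\begin{lem}\label{lem:sym}
We have $h_{\check\nu}=h_\nu$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:step} and Proposition~\ref{prop:proj}(1), $\mathsf P(\alpha)$ implies $\mathsf P\big(\alpha+(h_{\check\nu}-h_\nu)/4\theta_1\big)$. Iterating shows that $h_{\check\nu}\le h_\nu$. Now exchange $\mu$ and $\check\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}

We first find $\alpha_0>0$ for which $\mathsf P(\alpha_0)$ holds. By the Diophantine condition there is $C_1$ such that, for $m'=k/C_1$, the cell $[g(m')]_k$ determines $g(m')$ when $N$ is large. By (D) and Lemma~\ref{lem:cell},
\[
X(m',k)=(h-h_\nu)m'+o(1).
\]
For $t\ge m'$, write $g(t)=g(t-m')b$ and condition on $g(t-m')$. The metric is left-invariant, so (I2) gives
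\[
X(t,k)\ge\frac1N I([b]_k\mid[b]_0)-o(1)=(h-h_\nu)m'-o(1).
\]
Thus we may take $\alpha_0=(h-h_\nu)/C_1$.

Fix $\e_0>0$. Let $\e$ be given by Proposition~\ref{prop:proj}(2) for $\kappa=\min\{\alpha_0,\e_0/2\}$, and put $\e'=\min\{\e,\e_0\}/4$. Assume that $\mathsf P(\alpha)$ holds with constant $C$, for some $\alpha\in[\alpha_0,D-\e_0]$. Let $t\ge\max\{2Ck,k/c_0\}$. Then
\[
X(t,k')\ge\alpha k'-o(1)\qquad\text{for }k'\in[k_1,k_p].
\]
This is uniform in $k'$, by monotonicity and a finite grid. We split the sample space into two events.

On the first event, $X(t,k_i)\ge\alpha k_i+\e's$ for $i=1$ or $i=2$. Lemmas~\ref{lem:step} and~\ref{lem:sym} and Proposition~\ref{prop:proj}(1) then give
\begin{equation}\label{eq:increment}
X(t+m,k)\ge\alpha k+\e's/D-o(1).
\end{equation}

On the complementary event, the function $A$ of Lemma~\ref{lem:step} satisfies
\[
A(j)\ge\alpha j-\e's-o(1)\quad(j\le s),\qquad A(s)\le\alpha s+\e's+o(1).
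\]
By Proposition~\ref{prop:proj}(2), we have $\sigma>\e s$ there, outside an event of probability tending to $0$. So \eqref{eq:increment} holds again.

The ratio $s/k=(\theta_1-\theta_2)/4\theta_1$ is a positive constant. Hence $\mathsf P(\alpha)$ implies $\mathsf P(\alpha+\e'')$, with $\e''>0$ independent of $\alpha\in[\alpha_0,D-\e_0]$. After finitely many steps we reach $\mathsf P(\alpha)$ for some $\alpha>D-\e_0$. This is Theorem~\ref{thm:flat}, with $\e_0$ in place of $\e$. \qed

\section{From Flattening to Absolute Continuity}\label{sec:ac}

Let $\|\cdot\|$ denote total variation, and put $\zeta_n=\nu_{2n}-\nu_n$. By (A), $\zeta_n$ is exponentially small against Lipschitz functions. We show that a measure of nearly full dimension on $G$ turns this into smallness in norm.

\begin{lem}\label{lem:smooth}
There are $k,\e,c>0$ with the following property. Let $\omega$ be a measure of mass at most $1$ on a fixed bounded subset of $G$. Suppose that every ball of radius $\delta=e^{-kn}$ has $\omega$-measure $O(\delta^{D-\e})$. Then $\|\omega*\zeta_n\|\ll e^{-cn}$.
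\end{lem}

\begin{proof}
Let $\psi$ be a real function on $\B$ with $|\psi|\le1$, and put $\Psi(b)=\int\psi(by)\,d\zeta_n(y)$. We must bound $\int\Psi\,d\omega$.

The density of $\zeta_n$ has $C^1$ norm at most $e^{C_2n}$ for some $C_2$. So $\Psi$ is $O(e^{C_2n})$-Lipschitz on bounded sets. Take $k=C_2+1$, and smooth $\omega$ at scale $\delta$. The smoothed measure has density $O(\delta^{-\e})$ and mass at most $1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\Big|\int\Psi\,d\omega\Big|\ll e^{-n}+\delta^{-\e/2}\Big(\int\Psi(b)^2\phi(b)\,db\Big)^{1/2},
\end{equation}
where $\phi\ge0$ is a fixed smooth cutoff. The last integral equals $\iint\Theta\,d\zeta_n\,d\zeta_n$, where
\[
\Theta(y,y')=\int\psi(by)\psi(by')\phi(b)\,db.
\]
The function $\Theta$ is bounded. By invariance of Haar measure,
\[
|\Theta(gy,gy')-\Theta(y,y')|\ll d(g,1).
\]

Let $\Delta(y,y')\ge0$ be the Gram determinant of the differential $\g\to T_y\B\oplus T_{y'}\B$ of the action. It is a polynomial, and it is non-zero because $G$ has an open orbit in $\B\times\B$. Where $\Delta>0$, the function $\Theta$ is locally Lipschitz with constant $O(\Delta^{-1/2})$. For $0<\tau<1$, write
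\[
\Theta=\Theta\min\{1,\Delta/\tau\}+\Theta\,(1-\Delta/\tau)_+.
\]
The first term is $O(1/\tau)$-Lipschitz. By (A), its integral against $\zeta_n\times\zeta_n$ is $O(e^{-c_0n}/\tau)$.

For the second term, use $|\zeta_n|\le\nu_n+\nu_{2n}$, and apply (A) to the Lipschitz function $(1-\Delta/\tau)_+$. This gives the bound
\[
O\big(\nu^{\otimes2}(\Delta\le\tau)+e^{-c_0n}/\tau\big).
\]
Take $\tau=e^{-c_0n/2}$ and apply (C). We obtain $\int\Psi^2\phi\ll e^{-c_1n}$, with $c_1>0$ depending only on $\mu$. The lemma follows from \eqref{eq:CS} once $k\e<c_1/2$.
\end{proof}

\begin{prop}\label{prop:ac}
If $\mu$ is Diophantine and $h>h_\nu$, then $\nu$ has a density $\varphi$ with $\int\varphi\log^A(2+\varphi)<\infty$ for every $A$.
\end{prop}

\begin{proof}
Take $k,\e,c$ from Lemma~\ref{lem:smooth}. Apply Theorem~\ref{thm:flat} with $N=n$ and with $t\ge1$ a sufficiently large fixed integer. Call $g$ \emph{good} if it satisfies the inequality in that theorem. The remaining elements have $\mu^{*tn}$-measure $\eta(n)\to0$.

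On each unit cell $Q$, the good part of $\mu^{*tn}$ has the form $\mu^{*tn}(Q)\,g_Q\omega_Q$, where $g_Q\in Q$ and $\omega_Q$ satisfies the hypothesis of Lemma~\ref{lem:smooth}. The action of $g_Q$ preserves total variation. Summing over $Q$ gives
\[
\|\mu^{*tn}*\zeta_n\|\le O(e^{-cn})+\eta(n)\|\zeta_n\|.
\]
Convolution with $\mu$ does not increase the norm, and
\[
\zeta_{(t+1)n}=\sum_{i=0}^{t}\mu^{*in}*\mu^{*tn}*\zeta_n.
\]
For $n_j=(t+1)^j$, we deduce that
\[
\|\zeta_{n_{j+1}}\|\le O(e^{-cn_j})+(t+1)\,\eta(n_j)\,\|\zeta_{n_j}\|.
\]
Since $\eta(n_j)\to0$, it follows that $\|\zeta_{n_j}\|\ll_A n_j^{-A}$ for every $A$.

A similar telescoping sum gives $\|\nu_{n_{j+1}}-\nu_{n_j}\|\le t\|\zeta_{n_j}\|$. So the smooth measures $\nu_{n_j}$ converge in norm. By (A), their limit is $\nu$, which therefore has a density $\varphi$. The density of $\nu_{n_j}$ is at most $e^{C_2n_j}$, so
\[
\int_{\varphi>2e^{C_2n_j}}\varphi\le2\|\nu-\nu_{n_j}\|\ll_A n_j^{-A}.
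\]
This gives the stated integrability.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:dichotomy} and the Corollaries}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:dichotomy}}

The dichotomy is Proposition~\ref{prop:ac}. To obtain the formula, we record two facts that hold for every $\mu$.

First, $h_\nu\le2\rho(\lambda)$. Indeed, by (B), $g_n$ lies within distance $o(n)$ of $K\exp(n\lambda)K$. This neighborhood meets $e^{2\rho(\lambda)n+o(n)}$ unit cells. Now apply (I3) and Lemma~\ref{lem:cell}.

Second, if $\nu=\varphi\Leb$, then $h_\nu=2\rho(\lambda)$. Indeed,
\[
\log\frac{dg_n\nu}{d\nu}(\xi)=\log\varphi(g_n^{-1}\xi)-\log\varphi(\xi)+\log\frac{dg_n\Leb}{d\Leb}(\xi).
\]
Both $\xi$ and $g_n^{-1}\xi$ have law $\nu$, so the first two terms are bounded in probability. The last term is $2\rho(\lambda)n+o(n)$ by (B). Now use (D).

If $h_\nu=h$, the first fact gives the formula. If $h_\nu<h$, it follows from Proposition~\ref{prop:ac} and the second fact. \qed

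\subsection{Proof of Theorem~\ref{thm:main}}

If $h>2\rho(\lambda)$, then $h>h_\nu$, and Proposition~\ref{prop:ac} applies.

For the converse, let $\Gamma$ be the group generated by $\supp\mu$. It is Zariski dense and non-discrete, hence dense in $G$. So it acts ergodically on $(\B,\Leb)$. The measure $\nu$ is absolutely continuous and $\Gamma$-quasi-invariant, hence equivalent to $\Leb$.

Suppose that $h=h_\nu$. Then $(\B,\nu)$ is the Poisson boundary. So the action of $\Gamma$ on $(\B,\Leb)$ is amenable, and so is its extension, the action of $\Gamma$ on $G$ \cite{Z1}. But a countable dense subgroup of a connected Lie group acts amenably on it only if the Lie group is solvable \cite{Z2}. Therefore $h>h_\nu=2\rho(\lambda)$. \qed

\subsection{Proof of Corollary~\ref{cor:dim}}

Here $2\rho(\lambda)=d\chi$. By (B), $[g_N]_0\prec[\xi]_\chi$ and $[\xi]_\chi\prec[g_N]_0$. Lemma~\ref{lem:cell} therefore shows that $\nu$ has entropy dimension $h_\nu/\chi$. Both assertions now follow from Theorem~\ref{thm:dichotomy}. \qed

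\subsection{Proof of Corollary~\ref{cor:near}}

Let $\mu'=(\delta_1+\mu)/2$, whose entropy is $h/2$. By the strong Tits alternative \cite{Br}, there is $r=r(D)$ such that $(\supp\mu')^r$ contains two generators of a non-abelian free group. Hence convolution by $\mu'$, acting on $\ell^2$ of the group generated by its support, has norm at most $1-c$, where $c=c(p_0,D)>0$. Avez's inequality \cite{Av} gives $h\ge-4\log(1-c)$.

On the other hand,
\[
2\rho(\lambda)\le D\max_{g\in\supp\mu}\log\|\Ad g\|,
\]
which is smaller than this when $\supp\mu$ is close enough to $K$. Theorem~\ref{thm:main} applies. \qed

\end{document}
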